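\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathbb{M}}
\def\e{\varepsilon}
\def\OO{\mathcal O}
\def\n{\mathbf n}
\def\z{\mathbf z}

\begin{document}

\title[Supercritical problems in generic domains]{Infinitely many solutions for supercritical elliptic problems in generic exterior and noncontractible domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[ -\Delta u+\lambda u=|u|^{p-2}u,\qquad u\in H^1_0(\Omega),\qquad \Omega\subset\R^3, \]
in the supercritical range $p>6$. For all exponents outside a set without finite accumulation points, we find infinitely many bounded sign-changing solutions in a $C^1$-generic exterior domain if $\lambda>0$, and in a $C^1$-generic noncontractible bounded domain if $\lambda\ge0$. Outside strictly convex obstacles the result holds $C^\infty$-generically. No symmetry and no small parameter are assumed. The solutions are helical filaments stretched around the complement of the domain.
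\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with existence and multiplicity for the problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u+\lambda u=f(u):=|u|^{p-2}u\qquad&\mbox{in }\Omega,\\
u\in H^1_0(\Omega)\cap L^\infty(\Omega),
\end{cases}
\end{equation}
where $p>6$ and $\Omega\subset\R^3$ is a domain with nonempty compact boundary. Thus $\Omega$ is either bounded or exterior. We always assume $\lambda\ge0$ in the first case and $\lambda>0$ in the second.

Since $p$ exceeds the Sobolev exponent, variational methods do not apply directly, and the Poho\v{z}aev identity excludes nontrivial solutions in star-shaped domains. Up to the critical exponent, topology produces solutions. This was shown by Benci and Cerami \cite{BeC} and by Bahri and Lions \cite{BL} for subcritical problems in exterior domains, and by Bahri and Coron \cite{BC} for the critical problem in bounded domains. Rabinowitz asked whether it remains true for supercritical exponents, see \cite{Br}. Passaseo \cite{Pa} found noncontractible domains of $\R^N$ without any nontrivial solution, see also \cite{CFP}. His examples need $N\ge4$ and $p\ge 2(N-1)/(N-3)$, so they leave dimension three undecided.

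The existence results known to us rely on symmetry or on a small parameter. Boscaggin, Colasuonno, Noris and Weth \cite{BCNW}, following the approach of Cowan and Moameni \cite{CM}, recover compactness in cones of symmetric and monotone functions. In $\R^3$ they obtain, for every $p$, a positive solution outside certain obstacles of revolution. Related cones give solutions of the Lane--Emden equation outside other obstacles of revolution \cite{GG}, and nodal solutions in annuli \cite{KMM}. Without symmetry, the exponent is taken close to a critical one \cite{DPMW,PMP}, or the domain has a small round hole and $p$ avoids a sequence of resonant values \cite{PW}. Our aim is to dispense with both kinds of assumption.

We need some notation. For $k\in\{1,\infty\}$, let $\mathfrak D^k$ be the set of domains as above with boundary of class $C^k$ (only the bounded ones if $\lambda=0$). Two domains are close if they correspond under a diffeomorphism that is $C^k$-close to the identity. Writing boundaries as graphs over a fixed surface, one sees that $\mathfrak D^k$ is a Baire space. A property is \emph{generic} in an open subset of $\mathfrak D^k$ if it holds on a countable intersection of open dense subsets of it. A solution $u$ is \emph{nondegenerate} if $-\Delta+\lambda-f'(u)$ has trivial kernel in $H^1_0(\Omega)$.

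Our main result is the following.

\begin{theorem}\label{thm:main}
There is a set $\mathcal E\subset(6,\infty)$, independent of $\lambda$ and without finite accumulation points, such that the following holds for every $p\in(6,\infty)\setminus\mathcal E$. For a generic noncontractible $\Omega\in\mathfrak D^1$, problem \eqref{P} has a sequence of nondegenerate solutions $u_j$ with
\begin{equation}\label{eq:large}
\max u_j\to+\infty,\qquad \min u_j\to-\infty .
\end{equation}
This applies in particular to a generic exterior domain.
\end{theorem}

Consequently, for every $j$, the noncontractible domains with at least $j$ solutions contain an open dense set. So in dimension three, and for these exponents, no counterexample of Passaseo's type can be stable under $C^1$ perturbations. The topological assumption cannot be dropped, because strict star-shapedness is a $C^1$-open condition.

The solutions concentrate along curves of the following kind. Here $\n$ is the inner unit normal of $\Omega$.

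\begin{definition}\label{def:taut}
A \emph{taut loop} in $\Omega\in\mathfrak D^\infty$ is a smooth simple closed curve $\gamma\subset\overline\Omega$, parametrized by arclength $s$ and with curvature $\kappa_0$, such that
\begin{itemize}
\item[(i)] $\gamma\in\partial\Omega$ and $\gamma''=-\kappa_0\n$ wherever $\kappa_0>0$;
\item[(ii)] the zero set of $\kappa_0$ is a finite, possibly empty, union of nontrivial intervals, and just outside each endpoint $s_0$ the function $\kappa_0$ equals $e^{-c/|s-s_0|}$, $c>0$, times a function that is smooth and positive up to $s_0$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:loop}
Let $p\in(6,\infty)\setminus\mathcal E$ and let $\gamma$ be a taut loop in $\Omega\in\mathfrak D^\infty$. Then there are domains $\Omega_j\to\Omega$ in $\mathfrak D^\infty$ and nondegenerate solutions $u_j$ of \eqref{P} in $\Omega_j$ that satisfy \eqref{eq:large} and tend to zero uniformly away from $\gamma$.
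\end{theorem}

\begin{corollary}\label{cor:convex}
Let $p\in(6,\infty)\setminus\mathcal E$. Consider the $\Omega\in\mathfrak D^\infty$ whose complement has a component that is a convex body with positive Gauss curvature. Among them, the conclusion of Theorem~\ref{thm:main} holds generically in the $C^\infty$ topology.
\end{corollary}

These results have definite limits. They say nothing about positive solutions, for which Rabinowitz's question was first asked. They do not decide solvability in a prescribed domain, nor for $p\in\mathcal E$.

The building block is a screw-invariant solution of $-\Delta U=f(U)$ in $\R^3$ that decays exponentially away from its axis. Solutions of this type were introduced by Agudelo, K\"ubler and Weth \cite{AKW}. They exist for every $p>2$ and at every scale. Our starting point is that such a filament is under tension exactly when $p>6$, see \eqref{eq:tension}. A Dirichlet boundary repels it, so it can be stretched around an obstacle.

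As usual for concentration on curves \cite{MM,MMM,PMP}, the linearized operator has small eigenvalues, and we follow those works in building approximate solutions of high order. A rapidly oscillating phase along the curve also appears in \cite{MMM}. Here, however, we cannot locate the resonances. We show instead that every resonant mode is visible on the boundary, so that a tiny deformation of the domain compensates for it. The nondegeneracy of $U$ is obtained by analytic continuation \cite{Da,BT} from $p=2$, where the equation becomes logarithmic as in \cite{WZ}.

The rest of the paper has three sections and an appendix. Section~\ref{sec:loop} proves Theorem~\ref{thm:loop}, assuming the nondegeneracy of the filament. Section~\ref{sec:generic} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:convex}. The nondegeneracy is proved in Section~\ref{sec:profile}, using the analysis of the logarithmic vortex in Appendix~\ref{app}.

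\section{Proof of Theorem \ref{thm:loop}}\label{sec:loop}

\subsection{The helical profile}

Let $\M:=\R^2\times(\R/2\pi\Z)$, with points $x=(y,\phi)$. We write $(r,\theta)$ for the polar coordinates of $y$, and set $\vartheta:=\theta-\phi$ and $Z:=y\cdot\nabla_y$. A function is \emph{antiperiodic} if it changes sign under $\phi\mapsto\phi+\pi$.

\begin{definition}
A \emph{profile} is a solution of $\Delta U+f(U)=0$ on $\M$ that tends to zero as $r\to\infty$ and has the form $U=\mathfrak u(r,\vartheta)$, where
\[
\mathfrak u(r,\vartheta)=-\mathfrak u(r,-\vartheta)=\mathfrak u(r,\pi-\vartheta),\qquad \mathfrak u>0\ \mbox{ for } r>0,\ 0<\vartheta<\pi .
\]
It is \emph{nondegenerate} if the equation $\Delta\psi+f'(U)\psi=0$ has
\begin{itemize}
\item[(N1)] no antiperiodic $H^1$ solution outside the span of $U_{y_1},U_{y_2},U_\phi$;
\item[(N2)] no nonzero solution that is $\pi$-periodic in $\phi$ and has $\nabla\psi\in L^2(\M)$.
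\end{itemize}
\end{definition}

\begin{proposition}\label{prop:profile}
The set $\mathcal E$ of exponents $p>6$ without a nondegenerate profile has no finite accumulation point.
\end{proposition}

The proof is in Section~\ref{sec:profile}. We fix $p\in(6,\infty)\setminus\mathcal E$ and a nondegenerate profile $U_0$. Testing its equation with $U_0$ and $ZU_0$ gives $\int|\nabla U_0|^2=\int|U_0|^p$ and $\int(\partial_\phi U_0)^2=\frac2p\int|U_0|^p$. Hence the \emph{tension} is positive:
\begin{equation}\label{eq:tension}
\mathcal T:=\int_\M\Big(\frac12|\nabla_yU_0|^2-(\partial_\phi U_0)^2\Big)=\frac{p-6}{2p}\int_\M|U_0|^p>0 .
\end{equation}
Integration by parts and the screw symmetry show that
\begin{equation}\label{eq:pair}
\int_\M\big(\partial_{y_i}U_0-2y_i\partial_\phi^2U_0\big)\,\partial_{y_j}U_0=\mathcal T\delta_{ij}.
\end{equation}

For $0\le\beta<1$, let $C^j_\beta$ be the space of antiperiodic functions with finite norm $\sup_xe^{\beta r}\|\cdot\|_{C^{j,1/2}(B_1(x))}$. The antiperiodic Green function decays like $e^{-|y-y'|}$, so $\Delta:C^2_\beta\to C^0_\beta$ is invertible. By odd reflection the same holds, uniformly in $d$, for the Dirichlet problem in $\M_d:=\{y_1>-d\}$.

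No nonzero function in the span in (N1) has the symmetries of a profile. So for small $\e$ the implicit function theorem in $C^2_{1/2}$ gives a solution $U=U_\e\to U_0$ of
\[
\Delta U-\e^2\lambda U+f(U)=0
\]
with these symmetries. Put $\mu:=\sqrt{1+\e^2\lambda}$ and $k(y):=\mathsf K_1(\mu r)e^{i\theta}$, where $\mathsf K_1$ is the modified Bessel function.

\begin{lemma}\label{le:tail}
Uniformly for small $\e$ we have $U=T+R$, where $T=A\operatorname{Im}(k(y)e^{-i\phi})$ and $A\ge c>0$, and
\[
\frac{U}{r\sin\vartheta}\ge c(1+r)^{-3/2}e^{-\mu r}.
\]
For each $j$, the $C^{3,1/2}(B_1(x))$-norm of $Z^jU$ is at most $C_j(1+r)^{C_j}e^{-\mu r}$. For $r\ge2$, that of $Z^jR$ is at most $C_jr^{C_j}e^{-3r}$.
\end{lemma}

\begin{proof}
Expand $U$ in the functions $\sin l\vartheta$, $l$ odd. Since $p-1>5$, this gives $U=O(e^{-\mu r})$ and then the estimates for $j=0$. For $\e=0$ the first coefficient is a positive supersolution of Bessel's equation, so $A>0$, and Hopf's lemma gives the lower bound. Both facts persist for small $\e$.

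Assume the estimates up to order $j$. By oddness, $Z^iU$ vanishes on the nodal set of $U$, so $Z^iU/U\in C^{2,1/2}$ with polynomial bounds for $i\le j$. Now $Z^{j+1}f(U)$ is the sum of $f'(U)Z^{j+1}U$ and of $f(U)$ times a polynomial in these quotients. Thus it lies in $C^{1,1/2}$. Since $[\Delta,Z]=2\Delta_y$, Schauder estimates complete the induction.
\end{proof}

\begin{lemma}\label{le:linear}
Consider $\z=(w,\kappa,\omega,c)$, where $\kappa\in\R^2$, $\omega,c\in\R$, and $w\in C^2_\beta(\M_d)$ vanishes on $\partial\M_d$ and is orthogonal to $U_{y_1},U_{y_2},U_\phi$. For large $d$ and small $\e$, the map
\begin{multline*}
\mathcal L\z:=\Big(\Delta w+f'(U)w+\kappa\cdot(\nabla_yU-2yU_{\phi\phi})+2\omega U_{\phi\phi}+cU_\phi,\\ \int_{\M_d}\big(2U_\phi w_\phi+\omega U_\phi^2\big)\Big)
\end{multline*}
is an isomorphism onto $C^0_\beta(\M_d)\times\R$ with uniformly bounded inverse.
\end{lemma}

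\begin{proof}
The map is Fredholm of index zero, and the terms other than $\Delta w$ are compact, uniformly in $d$. If the claim failed, letting $d\to\infty$ and $\e\to0$ would give a nonzero solution of $\mathcal L\z=0$ on $\M$ with $U=U_0$. Test it with $\nabla U$. By \eqref{eq:pair} and parity in $y$ we get $\kappa=0$ and $c=0$. By scaling and (N1), $w=\omega(\alpha U+ZU)$ modulo derivatives of $U$, where $\alpha=2/(p-2)$. The second component of $\mathcal L\z$ is then $\omega(2\alpha-1)\int U_\phi^2$. As $p\ne6$, we find $\omega=0$ and $w=0$.
\end{proof}

\subsection{Approximate solutions}

We put $D:=\frac12\log(1/\e)$, and call a quantity \emph{negligible} if it is $O(\e^j)$ for every $j$.

\begin{proposition}\label{prop:approx}
Along a sequence $\e\to0$ there are diffeomorphisms $\Theta_\e\to\mathrm{id}$ in $C^\infty$, closed unit speed curves $\Gamma$ in $\Omega_\e:=\e^{-1}\Theta_\e(\Omega)$ with $\e\Gamma(\cdot/\e)\to\gamma$ in $C^\infty$, and functions $d(t)$ and $u_\e\in H^1_0(\Omega_\e)$ with the following properties. Here $r$ is the distance from $\Gamma$, $M\ge10$ is any fixed number, and $\e$ is small depending on $M$.
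\begin{itemize}
\item[(a)] $\Delta u_\e-\e^2\lambda u_\e+f(u_\e)$ is negligible in $L^2$. The function $u_\e$ is supported in $\{r\le D^2\}$, and $|u_\e|\le Ce^{-r/2}$, $\|u_\e\|_{W^{2,\infty}}\le\e^{-1}$, $\max(\pm u_\e)\ge c>0$.
\item[(b)] $d\ge0.9D$ and $|d'|\le\e^{1/2}$. The distance from $\Gamma(t)$ to $\partial\Omega_\e$ is at least $\frac34d(t)$, and it is at most $d(t)$ if $d(t)\le MD$.
\item[(c)] For every $\sigma>0$, the subset of $\partial\Omega_\e\cap\{r\le MD\}$ where $|\partial_\nu u_\e|\le\sigma$ has area at most $\e^{-C_M}\sigma$.
\item[(d)] The set $\{d\ge MD\}$ consists of at most $m_0$ proper arcs, with $m_0$ depending only on $\gamma$. Each lies within $\e^{M/2-3}$ of a segment. On the cylinder of radius $MD/2$ about that segment, $u_\e$ differs by at most $\e^{M/2-3}$ from a rigid copy of $U$ with the same axis.
\end{itemize}
\end{proposition}

\begin{proof}
We fix a large $K$ and achieve an error $O(\e^{K/6})$. A diagonal choice with $K\to\infty$ then gives the statement. Constants in this proof may depend on $K$. Let $\zeta$ be a smooth cutoff with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$.

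\smallskip
\emph{Step 1: the equation.} Choose a smooth orthonormal frame $(\gamma',\bar e_1,\bar e_2)$ along $\gamma$, with $\bar e_1=\n$ on $\gamma\cap\partial\Omega$. Put $\tau_0:=\bar e_1'\cdot\bar e_2$ and $\tau(t):=\e\tau_0(\e t)$. All functions of $t$ will have period $|\gamma|/\e$. The curvature $\kappa(t)\in\R^2$ is an unknown, from which we recover $\Gamma$ by solving
\begin{equation}\label{eq:frame}
\Gamma''=-\kappa_1e_1-\kappa_2e_2,\qquad e_1'=\kappa_1\Gamma'+\tau e_2,\qquad e_2'=\kappa_2\Gamma'-\tau e_1 .
\end{equation}
At the point $\Gamma(t)+y_1e_1+y_2e_2$ we look for $u_\e=W(y,\phi(t),t)$, where $\phi'=1-\tau+\omega(t)$. The rescaled equation follows from $\mathcal PW+f(W)=0$, where $h:=1+\kappa\cdot y$ and
\[
\mathcal P:=h^{-1}\operatorname{div}_y(h\nabla_y)+(h^{-1}\partial)^2-\e^2\lambda,\qquad
\partial:=(1+\omega)\partial_\phi+\partial_t-\tau(\partial_\phi+\partial_\theta).
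\]
Note that $(\partial_\phi+\partial_\theta)U=0$.

\smallskip
\emph{Step 2: the position of the boundary.} By Plancherel's theorem in $y_2$,
\[
F(d):=2\int_{\{y_1=-d\}}T_{y_1}^2=\mathrm{const}\int_\R\big(\sqrt{\mu^2+\xi^2}-\xi\big)^2e^{-2d\sqrt{\mu^2+\xi^2}}\,d\xi .
\]
So for $d\ge2$ we have $\log F=-2\mu d+O(\log d)$ and $(\log F)'\le-2$, and all derivatives of $\log F$ are bounded. Define $d(t)$ by
\begin{equation}\label{eq:d}
F(d(t))=\mathcal T\big(\e\kappa_0(\e t)+\e^K\big).
\end{equation}
Then $D-C\log D\le d\le KD+C\log D$, and Definition~\ref{def:taut}(ii) gives $|d^{(j)}|\le\e^jD^{C_j}$ for $j\ge1$.

On the support of $\kappa_0$, the section of $\Omega$ by the normal plane at $\gamma(s)$ is locally $\{y_1>y_2^2q_0(y_2,s)\}$. Extend $q_0$ smoothly to all $s$, and put $q:=\e y_2^2q_0(\e y_2,\e t)$. We shall construct $W$ on $\{y_1\ge-d+q,\ r\le KD\}$, with $W=0$ on the \emph{wall} $\{y_1=-d+q\}$.

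Estimates are made on the reference region $\{y_1\ge-d(t),\ r\le KD\}$. The field $\mathcal D:=\partial_t+(d'/d)Z$ is tangent both to $\{y_1=-d\}$ and to the nodal set of $U$. We write $G=\OO_j(\rho)$ if on this region
\[
\|\mathcal D^iG(\cdot,t)\|_{C^{j,1/2}(B_1(x))}\le C_{i,\eta}\,\e^{i-\eta}\rho(x,t)\qquad\mbox{for all } i\ge0,\ \eta>0 .
\]
Powers of $r$ and $D$ are absorbed by this notation. By Lemma~\ref{le:tail}, $U=\OO_3(e^{-r})$. The basic weight is
\[
\varpi:=\min\{\e e^{-r},\,e^{-d(t)}\}.
\]

\smallskip
\emph{Step 3: the ansatz.} As $f$ has only finitely many derivatives at zero, we obtain $W$ by deforming $U$ together with its nodal set. Let $y^*:=(-2d-y_1,y_2)$ and $r^*:=|y^*|$, so that $r^*\ge\max\{r,d\}$ and $r+r^*\ge2d$. For a large fixed $r_0$, define $a\ge0$ and $\chi$ by
\[
ae^{i\chi}=1-\big(1-\zeta(r-r_0)\big)\,k(y^*)/k(y).
\]
For $r\ge r_0+1$ this means that
\begin{equation}\label{eq:image}
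a\,T(y,\phi-\chi)=T(y,\phi)-T(y^*,\phi).
\end{equation}
Where $y_1+d\le d/2$, the asymptotics of $\mathsf K_1$ give $ae^{i\chi}=1-e^{-(y_1+d)(b+o(1))}$. Here $b=4\mu d/(r+r^*)\ge c$, and $o(1)$ holds with all derivatives. Elsewhere $ae^{i\chi}=1+O(e^{-cd})$. Hence, for every $j$, we have $\chi\to0$ in $C^j$, both $a-1$ and $\chi$ are $\OO_j(e^{r-r^*})$, and $a/\tanh(y_1+d)$ and its reciprocal are $\OO_j(1)$.

By Lemma~\ref{le:tail} and a partition of unity, there are a smooth antiperiodic function $\sigma$ and a smooth antiperiodic vector field $X$ on $\M$ with
\[
g:=\sigma U-X\cdot\nabla U\ge c(1+r)^{-1/2}e^{-\mu r},
\]
and such that $\sigma=\sin\vartheta$ and $X=\cos\vartheta\,\partial_\phi$ for $r\ge r_0-1$. Given an antiperiodic $w$ vanishing on $\{y_1=-d\}$, put $v:=w/(ag)$ and
\[
\Phi_0(y,\phi):=\big(y_1+\zeta(y_1+d)q,\ y_2,\ \phi+\chi\big),\qquad \Phi:=\Phi_0\circ(\mathrm{id}+vX).
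\]
We define $W$ by
\begin{equation}\label{eq:ansatz}
W\circ\Phi=(1+\sigma v)\,aU .
\end{equation}
To first order in $w$ this says $W\circ\Phi_0=aU+w$. Its advantage is that $f(W)\circ\Phi=(1+\sigma v)^{p-1}a^{p-1}f(U)$ depends smoothly on $v$.

Let $\widetilde W:=\zeta(r-KD/2)W$ and $J(t):=\int h^{-1}\partial\widetilde W\,\widetilde W_\phi\,dy\,d\phi$. This is the flux of wave action in Whitham's modulation theory. For $\z=(w,\kappa,\omega,c)$ depending on $t$, set
\[
\mathcal G(\z)=(\mathcal G_1,\mathcal G_2):=\Big(\big(\mathcal PW+f(W)\big)\circ\Phi+cU_\phi,\ \ J-\int_\M U_\phi^2\Big).
\]
We say that $\z$ has \emph{size} $\rho$ if $w=\OO_2(\rho\varpi)$ and its other components are $\OO_0(\rho\varpi|_{r=0})$. For $\mathcal G$ we use the same term, with $\OO_0$ in place of $\OO_2$.

We claim that $\mathcal G(0)$ has size $1$, and even $\mathcal G_1(0)=\OO_1(\varpi)$. Indeed, $\Delta-\e^2\lambda$ annihilates the right side of \eqref{eq:image}. The terms due to $R$, to $f(U)$ and to the cutoff at $r_0$ are $\OO_1(e^{r-r^*}e^{-3r})=\OO_1(e^{-2d}e^{-r})$. Those containing $\partial_t$ or $\tau$ are $\OO_1(\e e^{-r^*})$. Those containing $q$ are $\OO_1(\e e^{-r})$ and are supported in $\{r\ge d-1\}$. Finally $\mathcal G_2(0)=\OO_0(e^{-2d}+e^{-KD})$.

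\smallskip
\emph{Step 4: iteration.} Modify the operator $\mathcal L$ on $\M_{d(t)}$ in two ways. Replace $\Delta$ by its pullback under $\phi\mapsto\phi+\chi$. In the first component, replace the coefficients of $\kappa$ and $\omega$ by the partial derivatives of $\mathcal G_1$ at $0$ with respect to the values of these unknowns; this changes them by $\OO_0(e^{-r^*})$. Cut both modifications off beyond $r=KD$, and call the result $\mathcal L_t$.

For each $\beta<1$ we have $\|\mathcal L_t-\mathcal L\|\to0$, so Lemma~\ref{le:linear} applies to $\mathcal L_t$. In the variable $yD/d(t)$ the half-space is fixed and $\mathcal D=\partial_t$. By Lemma~\ref{le:tail}, the $i$-th $t$-derivative of $\mathcal L_t$ then has norm $O(\e^{i-\eta})$. Using $\beta=0$ and $\beta$ close to $1$, we conclude that $\mathcal L_t^{-1}$ preserves sizes.

Next, if $\z$ has size $1$ and $\dot\z$ has size $\rho\le1$, then
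\begin{equation}\label{eq:gain}
\mathcal G(\z+\dot\z)-\mathcal G(\z)-\mathcal L_t\dot\z\quad\mbox{has size }\e^{1/2}\rho .
\end{equation}
To see this, note first that division by $y_1+d$ costs one derivative. With Leibniz' rule this shows that $\dot v$, $\nabla\dot v$ and $a\nabla^2\dot v$ are $\OO_0(\rho\varpi e^r)$, and $\varpi e^r\le\e$. Each $\partial_t=\mathcal D-(d'/d)Z$ in place of a $\nabla$ gains a factor $\e$. The same holds for $v$ with $\rho=1$.

Now apply the chain rule to \eqref{eq:ansatz}. Second derivatives of $v$ always carry the factor $a$, because $X$ is parallel to $\partial_\phi$ wherever $a\ne1$. So $\mathcal G_1$ is a finite sum of coefficients $\OO_0(e^{-r})$ times smooth functions of the quantities just listed and of $\kappa,\omega,\kappa',\omega',c$. By Taylor's formula, the nonlinear terms contribute $\OO_0(\e\rho\varpi)$ to \eqref{eq:gain}. The derivative of $\mathcal G_1$ at $0$ in the direction $\dot w$ is
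\[
\big(\Phi_0^*\mathcal P+f'(aU)\big)\dot w+\dot v\,X\cdot\nabla\mathcal G_1(0).
\]
Its difference from the corresponding part of $\mathcal L_t$ consists of the last term and of terms containing $\partial_t$, $\tau$, $q$, $\e^2\lambda$ or $f'(aU)-f'(U)=\OO_0(\e)$. All of these are $\OO_0(\e\rho\varpi)$, and so are the terms with $\dot\kappa'$ or $\dot\omega'$.

The same argument applies to $J$ after the change of variables $\Phi$. Its derivative differs from the second component of $\mathcal L_t$ by terms with an extra factor $\e$, $e^{-r^*}$ or $e^{-KD/2}$. Each of these is $\OO_0(\e^{1/2})$. This proves \eqref{eq:gain}.

Starting from $0$, we perform $2K$ steps $\z\mapsto\z-\mathcal L_t^{-1}\mathcal G(\z)$. At each step we cut $\mathcal G_1$ off at the outer boundary and reduce the radius of the region by one. We end with $\z$ of size $1$ such that $\mathcal G(\z)$ has size $\e^K$. Including the error of the last cutoff,
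\begin{equation}\label{eq:almost}
\mathcal P\widetilde W+f(\widetilde W)=-c\,\zeta(r-KD/2)\,U_\phi\circ\Phi^{-1}+O(\e^{K/5}).
\end{equation}

\smallskip
\emph{Step 5: two conservation laws.} Multiply \eqref{eq:almost} by $h\widetilde W_\phi$ and integrate in $(y,\phi)$. Since $\widetilde W_\phi=0$ on the wall, the left side gives exactly $J'(t)=O(\e^K)$. Hence $c=O(\e^{K/6})$.

Next multiply \eqref{eq:almost} by $\widetilde W_{y_i}$. The terms $(\Delta_y+(1+\omega)^2\partial_\phi^2-\e^2\lambda)\widetilde W+f(\widetilde W)$ give the integral of $\frac12(\partial_\nu\widetilde W)^2\nu_i$ over the wall, where $\nu$ is the outer normal. By \eqref{eq:image} this equals $-F(d)\delta_{i1}+O(\e^{2-\eta})$. For the other terms we use that $W-U$ and its derivatives up to order two are $O(\e^{-\eta}(e^{-r^*}+\varpi))$, with an extra factor $\e$ for $t$-derivatives. By \eqref{eq:pair} they give $\mathcal T\kappa_i+O(\e^{2-\eta})$. From \eqref{eq:d} we obtain $\kappa=(\e\kappa_0,0)+O(\e^{2-\eta})$. Interpolating with $\kappa=\OO_0(\e)$,
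\begin{equation}\label{eq:curv}
\e^{-1}\kappa(\cdot/\e)\to(\kappa_0,0)\quad\mbox{in }C^\infty .
\end{equation}

\smallskip
\emph{Step 6: closing the curve.} Fix an arc on which $\kappa_0>0$. Variations of $\tau_0$ and $\kappa_0$ supported there change the holonomy of the frame equations by infinitesimal rotations about the tangent and binormal lines of the arc. These span the Lie algebra of rigid motions. Indeed, differentiating the former along the arc gives the rotations about the normal lines. So we have all rotations about all points of the arc, and these points are not collinear.

We can therefore embed $(\kappa_0,\tau_0)$ in a six-parameter family of such variations on which the holonomy is a local diffeomorphism. Steps 1--5 are uniform and continuous in these parameters and in $\e$. The total phase is $\int\phi'=|\gamma|/\e+O(\e^{-\eta})$. By \eqref{eq:curv} and Brouwer degree, for each large integer $j$ there are parameters tending to zero and $\e\sim|\gamma|/(2\pi j)$ for which the solution of \eqref{eq:frame} closes and the total phase is $2\pi j$.

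Near $\gamma$, define $\Theta_\e$ by
\[
\gamma(\e t)+y_1\bar e_1+y_2\bar e_2\ \longmapsto\ \e\Gamma(t)+(y_1-\e d(t))e_1+y_2e_2 ,
\]
and interpolate with the identity. Then $\Theta_\e\to\mathrm{id}$ in $C^\infty$, and (b) holds by the choice of $\bar e_1$. Where $\kappa_0>0$, the wall is exactly $\partial\Omega_\e$. Where $\kappa_0=0$ we have $d\sim KD$, and the support of $\widetilde W$ meets neither of them. Hence $u_\e:=\widetilde W(y,\phi(t),t)$ lies in $H^1_0(\Omega_\e)$, and the diagonal sequence satisfies (a).

On the wall, \eqref{eq:ansatz} and Lemma~\ref{le:tail} give $|\partial_\nu u_\e|\ge\e^{M}|\sin(\vartheta\circ\Phi^{-1})|$ for $r\le MD$. The argument of the sine has $t$-derivative $-1+o(1)$, and (c) follows. Finally, where $d\ge MD$, the quantities $\kappa$, $\omega$ and $W-U$ are $O(\e^{M/2-\eta})$. Integrating over a length $O(1/\e)$ gives (d). The number of arcs is bounded by Definition~\ref{def:taut}(ii).
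\end{proof}

\subsection{Estimates for the straight filament}

We now regard $U$ as a function of $(y,x_3)\in\R^3$, and put $V:=f'(U)$ and $L_0:=-\Delta+\e^2\lambda-V$. Unlabelled norms are $L^2$-norms. The potential $V$ is $\pi$-periodic in $x_3$. We call $v$ a \emph{$\xi$-wave} if $v(y,x_3+\pi)=e^{i\pi\xi}v(y,x_3)$, and take its norms over one period.

\begin{lemma}\label{le:straight}
Let $C_1\ge2$. There are $\delta_0,B>0$ such that the following hold for small $\e$.
\begin{itemize}
\item[(i)] Let $|\xi|\le\delta_0$ and let $v$ be a $\xi$-wave on $\{r<\rho\}$, where $1/\delta_0\le\rho\le\infty$. If $\|\nabla v\|\le C_1\|V^{1/2}v\|$, then $\delta_0\|V^{1/2}v\|\le\|L_0v\|$.
\item[(ii)] If $v\in H^2(\R^3)$ vanishes for $|x_3|\ge2|\gamma|/\e$, then $\|v\|\le\e^{-B}\|L_0v\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Otherwise there is a sequence with $\xi,\e,1/\rho\to0$, $\|V^{1/2}v\|=1$, $\|\nabla v\|\le C_1$ and $\|L_0v\|\to0$. Poincar\'e's inequality gives $\int_{\{r<R\}}|v|^2\le CR^3$ for $R\ge1$. Since $V$ decays exponentially, a local limit of the sequence is nonzero. This contradicts (N2).

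(ii) Let $v$ be a $\xi$-wave on $\R^3$ with $0<|\xi|\le\delta_0$. Then
\[
\xi^2\|v\|^2\le\|\nabla v\|^2\le\|V^{1/2}v\|^2+\|v\|\,\|L_0v\| .
\]
If the first term on the right is the larger one, (i) applies. In either case $\|v\|\le C\xi^{-2}\|L_0v\|$.

For $\xi\in[\delta_0,2-\delta_0]$, the operators $e^{-i\xi x_3}L_0e^{i\xi x_3}$ on $\pi$-periodic functions form an analytic Fredholm family of index zero. It is invertible at $\delta_0$, also for $\e=0$, and it converges in norm as $\e\to0$. Apply Rouch\'e's theorem to the determinants of local finite-dimensional reductions. The inverse then has a bounded number of poles near this interval, and it is bounded by a fixed negative power of the distance to them.

So the inverse is bounded by a fixed power of $1/\e$ outside a set of $\xi$ of measure $O(\e^2)$. For $v$ as in (ii), the Bloch components satisfy $\|v_\xi\|^2\le C\e^{-1}\|v\|^2$ by the Cauchy--Schwarz inequality. Hence that set carries only a fraction $O(\e)$ of $\|v\|^2$, and (ii) follows.
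\end{proof}

\subsection{Observability from the boundary}

Let $L:=-\Delta+\e^2\lambda-f'(u_\e)$.

\begin{proposition}\label{prop:obs}
For every $k$ there is $B_k$ such that, for small $\e$ in the sequence and all $\psi\in H^2\cap H^1_0(\Omega_\e)$,
\[
\|\psi\|\le\e^{-B_k}\big(\|L\psi\|+\|\partial_\nu u_\e\,\partial_\nu\psi\|_{H^{-k}(\partial\Omega_\e)}\big).
\]
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are $\psi$ with $\|\psi\|=1$ for which both terms in parentheses are negligible. These $\psi$ are bounded in $H^2$. By interpolation, $\partial_\nu u_\e\,\partial_\nu\psi$ is negligible in $L^2$. Since $\partial_\nu\psi$ is bounded in $L^4$, Proposition~\ref{prop:approx}(c) shows that $\partial_\nu\psi$ is negligible in $L^2(\partial\Omega_\e\cap\{r\le MD\})$ for every $M$.

\smallskip
\emph{Step 1: for every $M$, $\psi$ is negligible in $H^1$ on $\{r\le MD,\ d(t)\le MD\}$.} Fix $t_0$ with $d(t_0)\le MD$, and shrink by the factor $D$ about $\Gamma(t_0)$. The boundary becomes almost flat and lies at bounded distance. The rescaled potential is bounded on the image of $\{r\ge D/8\}$. We use the H\"older stability of the Cauchy problem \cite{ARRV}. It says that on a connected region, away from the part of its boundary that carries no data, a solution of bounded norm is bounded by a fixed positive power of the size of its Cauchy data and right-hand side. Thus $\psi$ is negligible on $\{D/4\le r\le MD,\ |t-t_0|\le D\}$, uniformly in $t_0$.

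To reach the axis, take Cartesian coordinates $(y,x_3)$ centered at $\Gamma(t_0)$, with $x_3$ along the tangent. Let $\varphi=\Lambda\varphi_0(y_1)$, where $\varphi_0'=3+\arctan y_1$. Splitting $e^\varphi\Delta e^{-\varphi}$ into its symmetric and antisymmetric parts, we get for compactly supported $v$ and large $\Lambda$
\[
\|e^\varphi\Delta v\|^2\ge\int(4\varphi''\varphi'^2-\varphi'''')e^{2\varphi}v^2\ge c\Lambda^3\int\frac{e^{2\varphi}v^2}{1+y_1^2}.
\]
A large fixed $\Lambda$ absorbs the potential. Together with the energy estimate this gives
\[
\|e^\varphi v\|+\|e^\varphi\nabla v\|\le CD\|e^\varphi Lv\|
\]
for $v$ supported in $\{|y|\le D/2,\ |x_3|\le2D^4\}$. Apply this to $\psi\exp(-\sqrt{1+x_3^2}/D^2)$, cut off at $|y|=D/3$ and at $|x_3|=D^4$. The commutator with the exponential has coefficients $O(D^{-2})$ and is absorbed. The first cutoff acts where $\psi$ is negligible, and the second where the exponential is negligible. Since $e^{\pm\varphi}\le\e^{-C}$, the claim follows.

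\smallskip
\emph{Step 2: reduction to a segment.} Fix a large $M$. The constants below do not depend on it. Poincar\'e's inequality, or $\lambda>0$, gives
\begin{equation}\label{eq:energy}
c\e^2\le\int\big(|\nabla\psi|^2+\e^2\lambda\psi^2\big)\le2\int f'(u_\e)\psi^2 .
\end{equation}
By Step 1, all but $O(e^{-cMD})$ of the last integral comes from the cylinders of radius $MD/4$ about the segments in Proposition~\ref{prop:approx}(d). If there are none, we have a contradiction. Otherwise choose the one with the largest contribution, and use coordinates in which the corresponding copy of $U$ is $U$ itself.

By Step 1 with $2M$, the function $\psi$ is negligible near the ends of the cylinder. Cutting it off there, we obtain a function $v$ on $\{r<MD/2\}\times\R$ with $\|L_0v\|\le e^{-cMD}$. By \eqref{eq:energy}, on $\mathcal C:=\{r<MD/4\}\times\R$ it satisfies
\begin{equation}\label{eq:v}
\|V^{1/2}v\|_{\mathcal C}\ge c\e,\qquad \|\nabla v\|_{\mathcal C}\le \tfrac12C_1\|V^{1/2}v\|_{\mathcal C},
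\end{equation}
where $C_1$ depends only on $m_0$.

\smallskip
\emph{Step 3: $v$ is almost $\pi$-periodic.} Let $Sv:=v(y,x_3+\pi)-v(y,x_3)$ and $m:=\lceil D\rceil$. The operator $S$ commutes with $L_0$. On $\{MD/8\le r\le MD/2\}$ we have $\|(-\Delta+\e^2\lambda)S^jv\|\le2^je^{-cMD}$. Use $\|S\cdot\|\le\pi\|\partial_{x_3}\cdot\|$ and Caccioppoli's inequality $m$ times, shrinking the annulus by a small fixed multiple of $M$ each time. This bounds $S^mv$ by $(C/M)^m$ in $H^1$ near $r=MD/4$.

Hence $\|L_0(\zeta(r-MD/4)S^mv)\|\le(C/M)^m$. Since $\e^{-B}\le e^{2Bm}$, Lemma~\ref{le:straight}(ii) gives $\|S^mv\|_{\mathcal C}\le(C/M)^m$ with a larger $C$. By H\"older's inequality in the Bloch variable and \eqref{eq:v},
\[
\|V^{1/2}Sv\|_{\mathcal C}\le\|V^{1/2}S^mv\|_{\mathcal C}^{1/m}\,\|V^{1/2}v\|_{\mathcal C}^{1-1/m}\le\frac CM\|V^{1/2}v\|_{\mathcal C}.
\]
For large $M$, the Bloch components of $v|_{\mathcal C}$ therefore satisfy
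\[
\int_{-1}^1\Big(\frac{\|\nabla v_\xi\|^2}{C_1^2}+\frac{\|L_0v_\xi\|^2}{\delta_0^2}+\mathbf 1_{\{|\xi|>\delta_0\}}\|V^{1/2}v_\xi\|^2\Big)d\xi<\int_{-1}^1\|V^{1/2}v_\xi\|^2d\xi .
\]
For some $\xi$ the same inequality holds between the integrands. This contradicts Lemma~\ref{le:straight}(i).
\end{proof}

\subsection{Deformations of the domain}

Fix $k\ge10$ and a domain $\Omega$ of class $C^{8}$. For $u\in H^2\cap H^1_0(\Omega)$ and small $Y\in H^k(\R^3;\R^3)$, let
\[
\mathcal F(u,Y):=\big[\Delta\big(u\circ(\mathrm{id}+Y)^{-1}\big)\big]\circ(\mathrm{id}+Y)-\lambda u+f(u)\in L^2(\Omega).
\]
This map is $C^4$, and its zeros correspond to solutions of \eqref{P} in $(\mathrm{id}+Y)(\Omega)$. With $L_u:=-\Delta+\lambda-f'(u)$ we have $D_u\mathcal F(u,0)=-L_u$. For $\psi\in H^2\cap H^1_0(\Omega)$,
\begin{multline}\label{eq:shape}
\int_\Omega\psi\,D_Y\mathcal F(u,0)Y=\int_{\partial\Omega}(Y\cdot\nu)\,\partial_\nu u\,\partial_\nu\psi\\+\int_\Omega(Y\cdot\nabla u)L_u\psi-\int_\Omega\mathcal F(u,0)\operatorname{div}(\psi Y).
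\end{multline}
For $u\in H^3$ this follows from $D_Y\mathcal F(u,0)Y=L_u(Y\cdot\nabla u)+Y\cdot\nabla\mathcal F(u,0)$, and in general by density.

Transversality alone does not make a solution persist, since it might exist only for a nowhere dense set of domains. The next lemma excludes this. The use of concentrated boundary variations in its proof is inspired by Henry \cite{He}.

\begin{lemma}\label{le:nondeg}
If $D\mathcal F$ is onto at a zero of $\mathcal F$, then every neighborhood of this zero contains a zero at which $D_u\mathcal F$ is invertible.
\end{lemma}

\begin{proof}
Locally the zeros form a manifold, and the projection to $Y$ is Fredholm of index zero. Take a nearby zero at which $m:=\dim\ker D_u\mathcal F$ is minimal, and suppose that $m\ge1$. Call the corresponding domain $\Omega$ and the solution $u_0$. By the constant rank theorem, the projection is locally a fibration with $m$-dimensional fibers over a submanifold $\mathcal N$ of codimension $m$.

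Let $u$ lie in the fiber over $\Omega$. By \eqref{eq:shape}, the normal velocities $h$ tangent to $\mathcal N$ are those orthogonal to $N:=\{\partial_\nu u\,\partial_\nu\psi:\psi\in\ker L_u\}$. So $N$ has dimension $m$ and does not depend on $u$. Thus $u\mapsto(\partial_\nu u)^2$ is a local diffeomorphism of the fiber onto a translate of $N$. Hence the fiber contains $u_\pm$ such that the functions $b_i:=\partial_\nu u_i$ satisfy
\[
b_+^2+b_-^2=2b_0^2,\qquad b_+^2\not\equiv b_0^2,\qquad 2|b_+^2-b_0^2|\le b_0^2 .
\]
For the last property, take $u_\pm$ halfway along a segment of the image, all of whose elements are nonnegative. Put $c_\pm:=1$, $c_0:=-2$ and $V_i:=f'(u_i)$.

Move the domain along a curve in $\mathcal N$ with initial velocity $h$, and lift this curve through each $u_i$. The three energies stay equal, because the energy is constant on fibers. By Hadamard's formula their first derivatives are $-\frac12\int hb_i^2$. Since $\Delta u_i=0$ on $\partial\Omega$, their second derivatives are
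\[
\int_\Omega\big(|\nabla\dot u_i|^2+(\lambda-V_i)\dot u_i^2\big)+\int_{\partial\Omega}\beta\,b_i^2 .
\]
Here $L_{u_i}\dot u_i=0$, $\dot u_i=-hb_i$ on $\partial\Omega$, and $\beta$ does not depend on $i$. Let $v_i$ solve $-\Delta v_i+\lambda v_i=0$ with the same boundary values, so that $L_{u_i}(\dot u_i-v_i)=V_iv_i$. Summing with the weights $c_i$ gives
\begin{equation}\label{eq:three}
\sum c_i\int\big(|\nabla v_i|^2+\lambda v_i^2\big)=\sum c_i\int V_iv_i^2+O\Big(\sum\|V_iv_i\|_{H^{-1}}^2\Big).
\end{equation}
By density this holds for all $h\in C^1(\partial\Omega)$ orthogonal to $N$.

Let $\Sigma\subset\partial\Omega$ be a small disc on which $b_+^2\ne b_0^2$. There no $b_i$ vanishes, and $(b_+,b_-)=\sqrt2\,b_0(\cos\alpha,\sin\alpha)$ for a function $\alpha$. The Dirichlet form of $v_i$ equals $\frac12\iint\mathcal K(x,x')(v_i(x)-v_i(x'))^2$ plus a weighted integral of $v_i^2$, both over $\partial\Omega$, where $\mathcal K(x,x')\sim(2\pi)^{-1}|x-x'|^{-3}$ near the diagonal. So for $h$ supported in $\Sigma$, the left side of \eqref{eq:three} is
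\begin{equation}\label{eq:douglas}
2\iint\mathcal K(x,x')\big(1-\cos(\alpha(x)-\alpha(x'))\big)(hb_0)(x)\,(hb_0)(x') .
\end{equation}

Suppose first that $\nabla\alpha(x_0)\ne0$ at some $x_0\in\Sigma$. In local coordinates take $h=h_0((x-x_0)/\sigma)$, where $h_0$ is a unit vector of a fixed $(m+1)$-dimensional subspace of $C_c^\infty(\R^2)$, chosen so that $h\perp N$. As $\sigma\to0$, \eqref{eq:douglas} divided by $\sigma^3$ approaches a positive multiple of the convolution form with kernel $x_1^2/|x|^3$, up to a rotation. This form is positive definite, since the kernel has Fourier transform $c\,\xi_2^2/|\xi|^3$. On the other hand, $|v_i|\le C\min\{1,\sigma^2|x-x_0|^{-2}\}$ and $V_i\le C\min\{1,|x-x_0|^2\}$. So the right side of \eqref{eq:three} is $O(\sigma^4)$, a contradiction.

Thus $b_i=\rho_ib_0$ on $\Sigma$ with constants $\rho_i$. Then $v_i=\rho_iv_0$, and \eqref{eq:douglas} vanishes. By strict convexity $\sum c_i|\rho_i|^p>0$. Hence $\sum c_i\rho_i^2V_i\ge cV_0$ in a relative neighborhood $G$ of a closed disc $\Sigma'\subset\Sigma$, in which all $V_i$ are comparable to $\operatorname{dist}(\cdot,\partial\Omega)^{p-2}$.

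Choose a sequence of $h\perp N$ supported in $\Sigma'$ such that the functions $V_0^{1/2}v_0$ are orthonormal in $L^2(G)$. They tend weakly to zero. By local estimates and the maximum principle, $v_0\to0$ uniformly away from $\Sigma'$. By compactness, $V_iv_i\to0$ in $H^{-1}$. So the right side of \eqref{eq:three} is at least $c+o(1)$, again a contradiction.
\end{proof}

\begin{lemma}\label{le:open}
A nondegenerate solution of \eqref{P} in $\Omega\in\mathfrak D^1$ persists in all nearby domains of $\mathfrak D^1$. It remains nondegenerate and varies continuously in $L^\infty$.
\end{lemma}

\begin{proof}
Pull the problem back to $\Omega$. The coefficients of the resulting divergence form operator converge uniformly, so its inverse converges in norm from $L^2$ to $H^1_0$. By De Giorgi's H\"older estimate and interpolation, it also converges from $L^2$ to $L^\infty$. Apply the implicit function theorem in $L^2\cap L^\infty$.
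\end{proof}

\subsection{End of the proof of Theorem \ref{thm:loop}}

Consider $\mathcal F$ on $\Omega_\e$, with $\e^2\lambda$ in place of $\lambda$. Near $(u_\e,0)$, its first and second derivatives are bounded by a fixed power of $1/\e$. We claim that $D\mathcal F(u_\e,0)$ has a right inverse with such a bound.

Otherwise, along a subsequence, there are $\psi\in L^2$ with $\|\psi\|=1$ such that $D\mathcal F(u_\e,0)^*\psi$ is negligible. Then $\psi$ differs negligibly from its spectral projection for $L$ on $[-1,1]$. So we may assume that $\psi\in H^2\cap H^1_0$ and that $\|L\psi\|$ is negligible. By \eqref{eq:shape}, $\partial_\nu u_\e\,\partial_\nu\psi$ is negligible in $H^{-k}(\partial\Omega_\e)$. This contradicts Proposition~\ref{prop:obs}.

Since $\mathcal F(u_\e,0)$ is negligible, the contraction principle gives a zero of $\mathcal F$ at negligible distance from $(u_\e,0)$, at which $D\mathcal F$ is still onto. By Lemma~\ref{le:nondeg} we may take it nondegenerate. We scale back by $u\mapsto\e^{-2/(p-2)}u(\cdot/\e)$. The resulting domains tend to $\Omega$ in $C^{k-2}$, and the solutions behave as stated by Proposition~\ref{prop:approx}(a). By Lemma~\ref{le:open} we may replace the domains by smooth ones. A diagonal argument in $k$ concludes the proof. \qed

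\section{Multiplicity in generic domains}\label{sec:generic}

To apply Theorem~\ref{thm:loop} we have to produce taut loops.

\begin{lemma}\label{le:loops}
Every noncontractible $\Omega\in\mathfrak D^1$ is a $C^1$-limit of smooth domains containing a taut loop.
\end{lemma}

\begin{proof}
We may assume that $\partial\Omega$ is real analytic. Let $\varrho$ be the signed distance from $\partial\Omega$, positive in $\Omega$, and fix a small $\eta>0$.

\smallskip
\emph{Step 1: a closed geodesic.} By Canino's version of the Lyusternik--Fet theorem \cite{Ca}, the closure of a smooth bounded noncontractible domain contains a nonconstant closed geodesic $\gamma$ of its length metric. Such a curve is $C^{1,1}$ and satisfies $\gamma''=-\kappa\n$, with $\kappa\ge0$ vanishing off the boundary. If $\Omega$ is exterior, we apply this to its intersection with a large ball. The geodesic does not touch the sphere, as one sees at a maximum of $|\gamma|$.

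By Albrecht and Berg \cite{AB}, a geodesic of finite length leaves or joins an analytic boundary only finitely often. So $\gamma$ consists of finitely many straight segments and finitely many \emph{curved arcs}. The latter are geodesics of the surface $\partial\Omega$ on which $\kappa$ has finitely many zeros. Two of them that are tangent lie on the same geodesic of $\partial\Omega$. Hence their union is a finite graph $G$ whose edges meet at nonzero angles.

\smallskip
\emph{Step 2: an inscribed polygon.} Let $\mathcal V\subset G$ be a finite set of mesh $\ell\ll\eta$ that contains the nodes of $G$ and the endpoints of the curved arcs. Replace each piece of a curved arc between consecutive passages through $\mathcal V$ by its chord. This gives a closed polygon $P$ with vertices $v_i\in\mathcal V$, possibly repeated. Integrating $\gamma''=-\kappa\n$ shows that at each $v_i$ it turns by an angle in $(0,C\ell)$, and that its outer bisector is $\n(v_i)+O(\ell)$.

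A point $x$ of a chord with endpoints $v',v''$ satisfies
\[
-\varrho(x)\le C\ell\operatorname{dist}(x,\{v',v''\}),\qquad \operatorname{dist}(x,\{v',v''\})\le C\operatorname{dist}(x,\mathcal V).
\]
The second inequality holds because the angles of $G$ are nonzero. Therefore
\begin{equation}\label{eq:height}
\varrho(v_i)-\varrho(x)\le\eta|x-v_i|\qquad\mbox{for all } x\in P\mbox{ and all }i,
\end{equation}
even with $C\ell$ in place of $\eta$.

\smallskip
\emph{Step 3: removing self-intersections.} Move each $v_i$ by $\sigma(-\n(v_i)+\beta t_i)$, where $t_i$ is tangent to $\partial\Omega$. For the vertices lying over a point $v\in\mathcal V$, take the $t_i$ to be generic vectors close to $e,2e,3e,\dots$, where $e$ is transversal to all branches of $\gamma$ through $v$. Fix $\beta>0$ so small that $\n(v)\cdot(-\n(v_i)+\beta t_i)\ge-1$ for all $i$ and all $v\in\mathcal V$. This is possible because equality holds when $\n(v_i)=\n(v)$.

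We check \eqref{eq:height} with $\eta/2$ for small $\sigma$. It is clear when $|x-v_i|\ge C\sigma/\eta$. For the remaining points, dilate by $1/\sigma$ about $v$ and let $\sigma\to0$. The vertices over $v$ become distinct points at height $-1$. Their edges become rays of slope $O(\ell)$, uniformly transversal to $e$. A straight segment with $v$ in its interior becomes a horizontal line at height at least $-1$, which misses these points by the generic choice. So the inequality holds in the limit with constant $C\ell$, and hence with $\eta/2$ for small $\sigma$.

No vertex now lies on a nonadjacent edge. A further, much smaller, generic displacement makes $P$ simple and keeps \eqref{eq:height}.

\smallskip
\emph{Step 4: adjusting the boundary.} Consider the domain
\[
\Big\{x:\ \varrho(x)>\max\big\{-\eta,\ \max_i\big(\varrho(v_i)-2\eta|x-v_i|\big)\big\}\Big\}.
\]
Its boundary is a graph over $\partial\Omega$ with Lipschitz norm $O(\eta)$. By \eqref{eq:height}, it contains all of $P$ except the vertices, which lie on its boundary.

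Round off each corner of $P$ at a tiny scale by a symmetric convex planar arc whose curvature is a rescaled multiple of $e^{-1/(1-s^2)}$. Near this arc, replace the boundary by the surface obtained by rotating the rounded curve about the bisector. At a slightly larger scale, interpolate between the two surfaces as graphs over the plane normal to the bisector. Both graphs have slope $O(\eta)$ and lie weakly below the edges, so the same is true of the interpolated one. Finally smooth the boundary away from the curve. The arcs are meridians, so the rounded polygon is a taut loop in a smooth domain at $C^1$-distance $O(\eta)$ from $\Omega$.
\end{proof}

\begin{proof}[$\bullet$ Proof of Theorem \ref{thm:main}]
Let $\mathfrak U_j$ be the set of noncontractible domains having a nondegenerate solution with $\max u>j$ and $\min u<-j$. It is open by Lemma~\ref{le:open}. It is dense by Lemma~\ref{le:loops} and Theorem~\ref{thm:loop}. Every domain in $\bigcap_j\mathfrak U_j$ has the required solutions. Exterior domains are noncontractible, since a large sphere does not bound in them.
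\end{proof}

\begin{proof}[$\bullet$ Proof of Corollary \ref{cor:convex}]
By the Lyusternik--Schnirelmann theorem \cite{Gr}, the boundary of the convex component carries a simple closed geodesic. It is a taut loop with $\kappa_0>0$. So the previous argument applies in $\mathfrak D^\infty$, without Lemma~\ref{le:loops}.
\end{proof}

\section{Nondegeneracy of the helical profile}\label{sec:profile}

In this section we prove Proposition~\ref{prop:profile}, and we allow every $p>2$. A profile corresponds to a positive symmetric solution of
\[
-\mathfrak u_{rr}-r^{-1}\mathfrak u_r-(1+r^{-2})\mathfrak u_{\vartheta\vartheta}=\mathfrak u^{p-1}
\]
in the half-plane $\{0<\vartheta<\pi\}$, with Dirichlet conditions. The planar Sobolev inequality on unit squares in $(r,\vartheta)$ bounds $\int_{\{r>R\}}|U|^p$ by $CR^{1-p/2}\|U\|_{H^1}^p$. So constrained minimization gives a profile for every $p$, cf.~\cite{AKW}.

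Put $\delta:=(p-2)/2$, $l_\delta(u):=(|u|^{2\delta}-1)/\delta$ and $u(r,\vartheta):=\mathfrak u(r/\sqrt\delta,\vartheta)$. Then
\begin{equation}\label{eq:resc}
-\Delta_yu-\delta^{-1}(u_{\vartheta\vartheta}+u)=l_\delta(u)u .
\end{equation}
Let $u_1(r)$ be the coefficient of $\sin\vartheta$ in the Fourier series of $u$.

\subsection{A priori bounds}

\begin{lemma}\label{le:apriori}
For every $P>2$ there is $C$ such that all profiles with $2<p\le P$ satisfy $\max u\ge1$ and, for $0\le\vartheta\le\pi$,
\begin{equation}\label{eq:harnack}
C^{-1}u_1\sin\vartheta\le u\le Cu_1\sin\vartheta,\qquad u\le Ce^{-r/C}.
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{eq:resc} with $u$ gives $\max u\ge1$. The quantity $(\max u)^{p-2}$ is bounded. Otherwise, blowing up $\mathfrak u$ would give a bounded positive solution of $-\Delta v=v^{\bar p-1}$, $\bar p\ge2$, in a plane or in a half-plane with Dirichlet conditions. There is none, by \cite{GS} if $\bar p>2$ and by comparison with Dirichlet eigenfunctions if $\bar p=2$. The Harnack inequality up to the boundary, applied to $\mathfrak u$, now gives the first part of \eqref{eq:harnack}. Consequently
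\begin{equation}\label{eq:u1}
-u_1''-r^{-1}u_1'+r^{-2}u_1=\big(l_\delta(u_1)+O(1)\big)u_1 .
\end{equation}

Suppose that $\Lambda:=l_\delta(\max u_1)\to\infty$ along a sequence. At the maximum, $r^{-2}\le\Lambda+C$. Normalize $u_1$ and rescale $r$ by $\sqrt\Lambda$. In the limit we get a nonzero nonnegative solution, on a half-line, of Bessel's equation of order one or of $v''+v=0$. This is impossible, so $u\le C$.

For the decay we use a Poho\v{z}aev function in the spirit of \cite{SW}. With integrals over $\vartheta\in(0,\pi)$, let $n(r):=\int u^2$ and
\[
\Pi(r):=r\int\Big(u_r^2-(r^{-2}+\delta^{-1})u_\vartheta^2+\frac{2u^p}{p\delta}\Big)+\frac2p\int uu_r+\frac{n}{pr}.
\]
For $r^2\ge p+2$ we have $\Pi\le Cr\int(u_r^2+u^2)$ and
\[
\Pi'=-\frac{2\delta}p\int u_r^2-\Big(\frac2p-\frac{p+2}{pr^2}\Big)\int u_\vartheta^2-\frac n{pr^2}\le-\frac np .
\]
Hence $\int_r^\infty n\le p\Pi(r)$. Put $r_1:=\sqrt{P+2}$. By Caccioppoli's inequality for \eqref{eq:resc},
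\[
\log\frac R{r_1}\int_R^\infty n\le p\int_{r_1}^R\frac{\Pi}r\,dr\le C\int_{r_1-1}^{R+1}n .
\]
Taking $R=2r_1$ gives $\int_0^\infty n\le C$, and then $\int_R^\infty n\le C/\log(R/r_1)$. By \eqref{eq:u1}, $u_1\to0$ as $r\to\infty$, uniformly over all profiles. The maximum principle for \eqref{eq:u1} gives the exponential bound.
\end{proof}

\subsection{Exponents close to two}

Let $p\to2$ along any sequence of profiles. Testing \eqref{eq:resc} with $u$ shows that $u-u_1\sin\vartheta\to0$ in $L^2$. By \eqref{eq:u1}, a subsequence of $u_1$ converges uniformly to a nonzero limit, which we write as $2e^{-1/2}\varphi$. Since $l_\delta(u)\to\log u^2$ and
\begin{equation}\label{eq:logsin}
\log\sin^2\vartheta=-2\log2-2\cos2\vartheta-\cos4\vartheta-\dots,
\end{equation}
projecting \eqref{eq:resc} on $\sin\vartheta$ gives
\begin{equation}\label{eq:vortex}
-\varphi''-r^{-1}\varphi'+r^{-2}\varphi=\varphi\log\varphi^2 .
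\end{equation}
The function $\varphi$ is $O(r)$ and decays exponentially. By Osgood's uniqueness theorem, $\varphi>0$ and $\varphi'(0)>0$. We call such a solution a \emph{vortex}. The following result is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:vortex}
The vortex is unique. The solutions $\Psi\in H^1(\R^2;\mathbb C)$ of
\begin{equation}\label{eq:linvortex}
-\Delta\Psi=(\log\varphi^2+1)\Psi+e^{2i\theta}\overline\Psi,\qquad\int|\log\varphi|\,|\Psi|^2<\infty,
\end{equation}
form a real space of dimension three. None of them, except zero, has the form $h(r)e^{i\theta}$ with $h$ real.
\end{proposition}

\begin{lemma}\label{le:N1}
There is $p_0>2$ such that for $2<p<p_0$ the profile is unique and satisfies \emph{(N1)}.
\end{lemma}

\begin{proof}
In the rescaled variables, the equation in (N1) reads
\[
-\Delta_y\psi-\delta^{-1}(\psi_{\phi\phi}+\psi)=Q\psi,\qquad Q:=l_\delta(u)+2|u|^{2\delta}.
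\]
By \eqref{eq:harnack}, $Q\le C$, and $Q\to-\infty$ as $r\to\infty$ and $\delta\to0$. Moreover $|Q|\le C+|\log\sin^2\vartheta|$ on compact subsets of $\{r>0\}$. So $L^2$-normalized antiperiodic solutions are bounded in $H^1$, have $\int|Q|\psi^2\le C$, and are precompact in $L^2$ as $\delta\to0$. Their limits have the form $\operatorname{Im}(\Psi(y)e^{-i\phi})$. By \eqref{eq:logsin}, $\Psi$ solves \eqref{eq:linvortex}; the origin is removable because it has zero capacity. Four orthonormal solutions would therefore contradict Proposition~\ref{prop:vortex}. This proves (N1).

The normalized difference of two profiles solves the same equation, with $Q$ averaged between them. Both profiles converge to the same vortex. The limit would be a nonzero solution $h(r)e^{i\theta}$ with $h$ real, which is excluded.
\end{proof}

For $\xi\in\Z$, let $\mathcal H_\xi$ be the space of complex functions on $\M$ that are $\pi$-periodic in $\phi$ and satisfy $\nabla\psi\in L^2$ and $(\partial_\theta+\partial_\phi)\psi=i\xi\psi$. We give it the norm $\|\nabla\psi\|+\|\psi\|_{L^2(r<1)}$. The form $\int(|\nabla\psi|^2-f'(U)|\psi|^2)$ is a compact perturbation of a coercive one. Condition (N2) says that it has trivial kernel on each $\mathcal H_\xi$.

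\begin{lemma}\label{le:N2}
For every $\xi\in\Z$ there is $p\in(2,p_0)$ for which the kernel on $\mathcal H_\xi$ is trivial.
\end{lemma}

\begin{proof}
We work in the original variables, and first show that the kernel has dimension at most one for $p$ close to $2$. Otherwise, along a sequence $p\to2$, it contains some $\psi$ whose mean in $\phi$ vanishes at $r=1$. Normalize so that $\max e^{-r}|\psi|=1$, and pass to the limit around the maximum point. By Harnack's inequality and $|U|\le C$, the potential $f'(U)$ converges there almost everywhere to a constant $V\in[0,1]$.

If the maximum point stays bounded, the limit solves $\Delta\psi+V\psi=0$ on $\M$ with $|\psi|\le e^r$. Its nonzero frequencies in $\phi$ would grow at a rate at least $\sqrt3$, so they are absent. What remains is a multiple of $J_{|\xi|}(\sqrt Vr)e^{i\xi\theta}$, or of $r^{|\xi|}e^{i\xi\theta}$ if $V=0$. It vanishes at $r=1$, so it is zero. If the maximum point escapes, the limit solves the same equation on a flat cylinder, with $|\psi|\le e^r$ for all $r\in\R$. No characteristic exponent $\pm\sqrt{4j^2-V}$ has real part $1$, so again it is zero. Both cases contradict the normalization.

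If the kernel were nontrivial for all $p$ close to $2$, it would have constant dimension. The profile depends continuously on $p$, so the Morse index on $\mathcal H_\xi$ would be constant as well. But the mean of $f'(U)$ in $\phi$ tends to $1$ on $\{1\le\sqrt\delta\,r\le2\}$. Test functions $h(r)e^{i\xi\theta}$ supported there show that the index tends to infinity.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:profile}}

Let $e_*:=r\sin\vartheta\,(1+r)^{-3/2}e^{-r}$. Let $\mathcal X$ be the space of functions $e_*v$ with the symmetries of a profile, where $v$ is bounded and continuous, normed by $\|v\|_\infty$. For $\eta>0$, consider functions with these symmetries that are $O(e^{-(1+\eta)r})$. As in Lemma~\ref{le:tail}, $(-\Delta)^{-1}$ maps them compactly into $\mathcal X$. It maps the nonzero ones that are nonnegative for $0<\vartheta<\pi$ into the open cone $\{\inf v>0\}$.

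On this cone $f(e_*v)=f(e_*)v^{p-1}$. Hence $(p,U)\mapsto U-(-\Delta)^{-1}f(U)$ is real analytic, and its derivative in $U$ is Fredholm of index zero. Its zeros are the profiles. By Lemma~\ref{le:apriori}, those with $p$ in a compact subset of $(2,\infty)$ form a compact set.

We use the analytic continuation theorem of Dancer and Buffoni--Toland, see \cite{Da}, \cite[Chapter 9]{BT} and \cite{CWW}. Call a zero regular if the derivative in $U$ is invertible there. The theorem states that every connected component of regular zeros of such a map lies on a path of zeros, parametrized by $\R$, with two properties. Near each parameter the path has an injective analytic reparametrization. Either it is a closed loop, or it passes at most once through each regular zero and eventually leaves every compact set in both directions.

Apply this to the branch over $(2,p_0)$ from Lemma~\ref{le:N1}. The path is not a loop, and $p\to2$ in one direction. By uniqueness it cannot return to $p=2$, so $p\to\infty$ in the other direction.

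Along the path, $f'(U)$ is locally analytic with values in $e^{-\eta r}L^\infty$ for some $\eta>0$. The nullity of an analytic Fredholm family equals its minimum outside a locally finite set of parameters. So (N1) holds outside such a set, by Lemma~\ref{le:N1}. By Lemma~\ref{le:N2}, the same is true of the triviality of the kernel on each $\mathcal H_\xi$. Thus (N2) holds outside a countable set, and in particular at one parameter. Applying the same principle on the whole $\pi$-periodic space, (N2) holds outside a locally finite set.

For every $P$, a compact piece of the path covers all $p\in[6,P]$. It contains only finitely many degenerate profiles. Hence $\mathcal E\cap[6,P]$ is finite. \qed

\appendix
\section{Proof of Proposition \ref{prop:vortex}}\label{app}

\emph{Step 1: convexity and uniqueness.} Put $g:=\sqrt r\,\varphi$, $u:=-g'/g$, $z:=ru$ and $c:=r^2(u'-1)$. Equation \eqref{eq:vortex} reads $u'=u^2-\frac3{4r^2}+\log\varphi^2$. Differentiating,
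\begin{equation}\label{eq:ric}
u''=2u(u'-1)+\frac3{2r^3}-\frac1r,
\end{equation}
that is,
\[
rz'=z+c+r^2,\qquad rc'=2(z+1)c+\tfrac32-r^2 .
\]
At the origin $z\to-\frac32$ and $c\to\frac32$. For constant $b$, the function $h_b:=g^2(c-b)/r^2$ tends to zero at $0$ and at $\infty$. It satisfies $h_b'=g^2k_b/r^2$, where
\[
k_b=2bu+\frac{2b+\frac32}r-r,\qquad k_b'=2b-1+\frac{2bc-2b-\frac32}{r^2}.
\]
Since $k_{1/2}'<0$ where $c\le\frac12$, the function $h_{1/2}$ has no nonpositive minimum. Since $k_{3/2}'>0$ where $c\ge\frac32$, the function $h_{3/2}$ has no nonnegative maximum. Therefore
\begin{equation}\label{eq:c}
\tfrac12<c<\tfrac32 .
\end{equation}
If $\tilde\varphi$ is another vortex and $w:=u-\tilde u$, then \eqref{eq:ric} gives $(g\tilde gw')'=g\tilde g(u'+\tilde u'-2)w$. Testing with $w$ and using \eqref{eq:c}, we get $w=0$. So $\tilde\varphi$ is a multiple of $\varphi$, and by \eqref{eq:vortex} they are equal.

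\smallskip
\emph{Step 2: we claim that}
\begin{equation}\label{eq:z}
z>\tfrac12r^2-\tfrac52 .
\end{equation}
The functions $A:=c-\frac12\in(0,1)$ and $B:=z+\frac52-\frac12r^2$ tend to $1$ at the origin. They solve the cooperative system
\begin{equation}\label{eq:AB}
rA'=(1+2A)B+(r^2-3)A-\tfrac12r^2,\qquad rB'=A+B-2+\tfrac12r^2=z+c .
\end{equation}
Where $B'=0$ we have $r(rB')'=(3-2c)(c+\frac12)>0$. So every critical point of $B$ is a strict minimum.

Suppose that $B$ has a first zero $\bar r$, and put $r_1:=\max\{\bar r,\sqrt2\}$. Then $B'\le0$ up to $\bar r$. By \eqref{eq:AB} and $A<1$, this remains true up to $r_1$, and $A>0$ forces $r_1<2$. On $(0,r_1]$ we have $z\le-c$, so
\[
rA'\le(3-2c)(c+\tfrac12)-r^2\le4(1-A)-r^2 .
\]
Integration gives $A\le1-r^2/6$ there.

Write $r=\sqrt2(1+t)$, and let $\bar A:=\frac23(1-t)$ and $\bar B:=\frac23t^2$ for $0\le t\le1$. At $r_1$ we have $A\le\bar A$ and $B\le0\le\bar B$. Inserting $(\bar A,\bar B)$ in \eqref{eq:AB}, the left sides exceed the right sides by
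\[
(1-t)^2+\tfrac29t^2(10t-1)>0\qquad\mbox{and}\qquad\tfrac13(1-t^2)\ge0,
\]
respectively. By comparison $A(2\sqrt2)\le0$. This contradicts \eqref{eq:c} and proves \eqref{eq:z}.

\smallskip
\emph{Step 3: eigenvalue bounds.} Let $H_l:=-\partial_r^2-r^{-1}\partial_r+l^2r^{-2}-\log\varphi^2$ on $L^2(r\,dr)$, with eigenvalues $\lambda_1(H_l)<\lambda_2(H_l)<\dots$. After conjugation by $\varphi$ it becomes $-\partial_r^2+2u\partial_r+(l^2-1)r^{-2}$ on $L^2(g^2dr)$, and we use this form. We claim that, for $l\ge1$,
\begin{equation}\label{eq:eig}
\begin{gathered}
\lambda_1(H_l)\ge\sqrt{l^2+3}-2,\qquad \lambda_1(H_2)\le1,\\
\lambda_2(H_0)>\tfrac32,\qquad\lambda_2(H_1)>2,\qquad\lambda_2(H_2)>3 .
\end{gathered}
\end{equation}

Let $k:=\sqrt{l^2+3}-2$. By \eqref{eq:z}, $H_lr^k\ge kr^k$, which gives the first bound. After conjugation by $r^k$ we even have $H_l\ge k+G$, where $G:=-\partial_r^2+2(u-k/r)\partial_r$. The spectral gap of $G$ is at least $\inf(G\rho)'/\rho'$ for any $\rho$ with $\rho'>0$, see \cite{CW}; this follows by differentiating the Neumann eigenfunctions on compact intervals. Take $\rho'=r^j$, where $j>0$ solves $j^2+(4+2k)j=1+2k$. By \eqref{eq:c} and \eqref{eq:z},
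\[
\frac{(G\rho)'}{\rho'}=\frac{2j(z-k)-j(j-1)+2k}{r^2}+2u'\ge j+2 .
\]
Thus $\lambda_2(H_l)\ge k+j+2=\sqrt{(k+2)^2+2k+1}$. This is $\sqrt5>2$ for $l=1$, and $\sqrt{4+2\sqrt7}>3$ for $l=2$.

For $H_0$, choose $r_0$ with $\frac1{2r_0}-u(r_0)=b:=\frac{2r_0}{2r_0^2+1}$, and put $\rho:=\frac1{2r}-u-b$. Then $z(r_0)<\frac12$, so $r_0^2<6$ by \eqref{eq:z}. By \eqref{eq:c} and \eqref{eq:ric},
\[
\frac{\rho}{r_0-r}\ge1+\frac1{rr_0},\qquad (H_0-2)\rho=\frac{2b}{r^2}(r-r_0)\Big(r-\frac1{2r_0}\Big).
\]
With $x=rr_0$ we obtain, on both sides of $r_0$,
\[
\frac{H_0\rho}{\rho}\ge2-2br_0\max_{x>0}\frac{x-\frac12}{x(x+1)}\ge2-\frac{24}{13}(2-\sqrt3)>\frac32 .
\]
So $H_0>\frac32$ on functions vanishing at $r_0$, and $\lambda_2(H_0)>\frac32$.

In the last computation, integrals are taken with respect to $r\,dr$. The Nehari and Poho\v{z}aev identities for \eqref{eq:vortex} give $\int(\varphi'-\varphi/r)^2=\int\varphi^2$. Since $2\int\varphi^2=-\int r\varphi(\varphi'-\varphi/r)$, the Cauchy--Schwarz inequality yields $\int r^2\varphi^2\ge4\int\varphi^2$. The test function $\rho=r$ then gives $\lambda_1(H_2)\le4\int\varphi^2/\int r^2\varphi^2\le1$. This proves \eqref{eq:eig}.

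\smallskip
\emph{Step 4: the kernel.} Expand $\Psi=\sum\Psi_le^{il\theta}$ in \eqref{eq:linvortex}. The real part of $\Psi_1$ lies in the kernel of $H_1-2$, which is trivial by \eqref{eq:eig} and $\lambda_1(H_1)=0$. Its imaginary part lies in $\ker H_1=\R\varphi$. For $j\ge1$, the pair $(\Psi_{1+j},\overline{\Psi_{1-j}})$ lies in the kernel of
\[
M_j:=\begin{pmatrix}H_{j+1}-1&-1\\-1&H_{j-1}-1\end{pmatrix}.
\]
The eigenvalues of $M_j$ increase strictly with $j$. Since $\lambda_1(H_2)\le1$, we have $\lambda_1(M_3)<0$. Since
\[
(\lambda_1(H_3)-1)(\lambda_1(H_5)-1)\ge(\sqrt{12}-3)(\sqrt{28}-3)>1,
\]
we have $M_j>0$ for $j\ge4$. Finally $M_1\ge\operatorname{diag}(H_2-3,\,H_0-\frac32)$, so $\lambda_3(M_1)>0$.

Translations give a zero eigenvalue of $M_1$, and $\lambda_1(M_1)<0$. Hence $\lambda_2(M_1)=0$ is simple, and $\lambda_1(M_j)<0<\lambda_2(M_j)$ for $j=2,3$. The solutions of \eqref{eq:linvortex} are therefore spanned by $i\varphi e^{i\theta}$ and the two partial derivatives of $\varphi e^{i\theta}$. \qed

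\end{document}
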